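\documentclass[a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Rev}{\mathcal{R}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\esp}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\lara}[1]{\langle #1\rangle}

\begin{document}

\title{{\bf Exponential growth of waves outside a slowly moving convex body}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article shows that convexity of a periodically moving obstacle does not rule out parametric resonance. For every $V>0$ we construct a smooth, strictly convex, non-trapping body in $\R^3$, moving periodically with speed less than $V$, outside which the wave equation with Dirichlet condition has a Floquet solution of finite, exponentially growing energy. The tools are a parametrix for reflection at a vibrating wall, valid for times logarithmic in the frequency, and a trace inequality which turns transient amplification into an unstable eigenvalue.\\

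MSC 2020: 35L05, 35P25; 35B34, 35L20.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This article concerns the long-time behaviour of waves reflected by a moving body. Let $\Ob(t)\subset\R^3$ be compact bodies which depend smoothly on $t$, stay in a fixed ball and move with normal speed less than $1$. Consider the mixed problem
\begin{equation}\label{mixed}
\begin{split}
\Box u:=\partial_t^2u-\Delta u&=0,\qquad x\in\R^3\setminus\Ob(t),\\
u&=0,\qquad x\in\partial\Ob(t).
\end{split}
\end{equation}
If the body is at rest, energy is conserved. If it is also convex, or merely star-shaped, local energy decays exponentially \cite{LMP,LP}. A moving boundary does work on the wave, and even boundedness of the energy becomes a question.

Cooper and Strauss \cite{C,CS76} proved boundedness and decay under geometric conditions on the motion, and they extended the Lax--Phillips theory to periodic motions \cite{CS82}. Popov and Rangelov \cite{PR} obtained exponential growth from trapped rays. For non-trapping periodic perturbations the long-time behaviour is governed by a discrete set of Floquet multipliers \cite{P89,V}. Local energy decay and global Strichartz estimates are then known under the additional hypothesis that no multiplier has modulus $\ge1$, see \cite{K,P06}. Colombini, Petkov and Rauch \cite{CPR} showed that this hypothesis can fail for non-negative time-periodic potentials. To our knowledge it has remained open whether it can fail for a convex obstacle, which has no cavity in which a wave could be kept while it is amplified.

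We prove that it can, however small a bound is imposed on the speed. For every $V>0$ there is a smooth, $T$-periodic, non-trapping motion of strictly convex bodies, with normal speed less than $V$, for which \eqref{mixed} has a non-zero solution of finite energy with
\[
u(t+T,x)=\mu\,u(t,x),\qquad |\mu|>1.
\]
The full statement is Theorem \ref{theo_main}.

Let us describe the mechanism. The body is a long rod, and a wave packet of large frequency $k$ travels almost parallel to it. The transverse velocity of the packet is so small that the rod has time to go round it and reflect it alternately from two sides. At each reflection the rod vibrates with frequency $2k$ and amplitude of order $1/k$. This produces a small packet running in the opposite direction, and on a sufficiently long rod the two families of packets reinforce each other. The principle is that of backward-wave oscillation and phase conjugation in nonlinear optics \cite{Ha,YP}.

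Geometric optics justifies this picture for times of order $\log k$. On such intervals the energy estimate loses only a power of $k$, so errors of size $O(k^{-\infty})$ remain harmless. Growth over a finite time does not by itself produce an eigenvalue of a non-normal operator. We therefore close the cycle with a period of rest and compare a lower bound for the trace of the monodromy operator with the upper bound that stability would imply. Finding poles by comparing a trace with a counting bound is familiar from stationary scattering \cite{SZ}.

The paper is organised as follows. Section \ref{sec_basic} collects the facts we need from scattering theory and studies the period of rest. Section \ref{sec_wall} treats a vibrating plane wall and a chain of reflections at such walls. In Section \ref{sec_amp} we realise the chain by one convex body and construct the parametrix. Section \ref{sec_main} contains the main theorem, its proof and some remarks on its scope.

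\section{Basic notions}\label{sec_basic}

\subsection{Energy and the Lax--Phillips operators}
Functions are complex valued. We write $\nu$ for the unit normal pointing out of $\Ob(t)$, and $b_\nu$ for the velocity of the boundary in that direction. The energy space is the completion of $C_c^\infty(\R^3\setminus\Ob(t))^2$ in the norm $\|f\|^2=\int|\nabla f_0|^2+|f_1|^2$. We use the same letter for a solution and its Cauchy data. Problem \eqref{mixed} is well posed in these spaces and has finite propagation speed \cite{CS76}, \cite[Section 24.1]{Ho}.

{\bf The energy estimate.}
Suppose that $\zeta(t,x)$ is a real Lipschitz vector field with $|\zeta|\le1/2$, and that $\zeta\cdot\nu\ge b_\nu$ on the boundary. If $u$ vanishes on the boundary, then
\begin{equation}\label{energy}
\|u(t)\|\le C\esp^{C(t-t')}\Big(\|u(t')\|+\int_{t'}^t\|\Box u(t'')\|_{L^2}\,dt''\Big),\qquad t\ge t',
\end{equation}
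where $C$ depends only on the Lipschitz constant of $\zeta$. Indeed, the quantity $\frac12\|u\|^2+\operatorname{Re}\int\overline{u_t}\,\zeta\cdot\nabla u$ is equivalent to $\|u\|^2$. Since $u_t=-b_\nu\partial_\nu u$ on the boundary, its derivative is
\[
\frac12\int_{\partial\Ob(t)}(1-b_\nu^2)(b_\nu-\zeta\cdot\nu)|\partial_\nu u|^2+O\big(\|u\|^2+\|u\|\,\|\Box u\|_{L^2}\big),
\]
and Gronwall's inequality applies. No bound on the acceleration of the body is involved.

By Green's formula the bilinear form
\[
[f,g]=\int(f_1g_0-f_0g_1)\,dx
\]
is constant along pairs of solutions of \eqref{mixed}, one of which has compact support in $x$. For $g$ supported in a fixed ball, Hardy's inequality gives $|[f,g]|\le C\|f\|\|g\|$. Time reversal is denoted by $\Rev(f_0,f_1)=(f_0,-f_1)$.

{\bf Loops.}
Fix a smooth body $\Ob$ which is \emph{strictly convex}, that is, has positive principal curvatures. Let $H$ be its energy space and $U(t)$ the unitary group for $\Ob$ at rest. In this section $|x|$ is measured from a fixed point of $\Ob$, and all bodies lie in $|x|<R-3$. A \emph{loop} is a motion on a compact time interval which coincides with $\Ob$ near both endpoints. We denote a loop by its propagator $W:H\to H$.

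Let $D_\pm\subset H$ consist of the data whose free solutions vanish for $|x|<R\pm t$, $\pm t\ge0$. These subspaces are orthogonal \cite{LP}. Put $\K=H\ominus(D_+\oplus D_-)$, and let $P$ be the orthogonal projection onto $\K$. Solutions which vanish near the obstacle do not feel its motion. Hence $W$ maps $D_+$ isometrically into itself, and $W^*$ does the same with $D_-$. It follows that the operators
\[
Z(W)=PW|_{\K},\qquad Z(t)=Z(U(t)),
\]
satisfy $Z(W_2W_1)=Z(W_2)Z(W_1)$, as in \cite{CS82}. Moreover $Z(t)^*=\Rev Z(t)\Rev$.

{\bf The body at rest.}
We use two classical theorems.
\begin{itemize}
\item[(F1)] For every $R'$ the kernel of the Dirichlet wave group of $\Ob$ is smooth, up to the boundary, in $|x|,|y|<R'$ for all sufficiently large $t$. This follows from propagation of singularities \cite{MS}.
\item[(F2)] The meromorphic continuation of the cut-off Dirichlet resolvent of $\Ob$ has a non-zero pole \cite{LP69}.
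\end{itemize}
Let $Q$ be the difference between $U(2R)$ and the free evolution over time $2R$. It depends only on the data in a fixed ball and produces data supported in a fixed ball. The free evolution over time $2R$ maps $D_-^\perp$ into $D_+$. Thus $Z(t+4R)=PQU(t)Q|_\K$, see \cite[Chapter V]{LP}, and $U(t+2R)e=U(t)Qe$ in $|x|<R$ for $e\in\K$, $t\ge0$.

By (F1) we may therefore fix $t_0\ge4R$ with three properties. The singular values of $Z(t_0)$ are $O(j^{-\infty})$. For $e\in\K$ the solution $U(t)e$ is smooth in $t\ge t_0$, $|x|<R$, with local bounds for all derivatives in terms of $\|e\|$. Finally, the kernel $\Lambda(t,x,y)$ of the Dirichlet-to-Neumann map of $\Ob$ is smooth for $t\ge t_0$. This kernel is real and symmetric in $x,y\in\partial\Ob$.

\begin{proposition}\label{prop_LP}
Let $W=U(t_0)W'$, where $W'$ is a loop.
\begin{itemize}
\item[(i)] If $Z(W)$ has an eigenvalue $\mu$ with $|\mu|>1$, then $\mu$ is an eigenvalue of $W$ and $\bar\mu$ is an eigenvalue of $W^*$.
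\item[(ii)] Otherwise $|\tr Z(W)|\le C_N\|W\|^{1/N}$ for all $N\ge2$, with $C_N$ independent of $W'$.
\end{itemize}
\end{proposition}
\begin{proof}
$(i)$ If $Z(W)f=\mu f$, then $g=Wf-\mu f\in D_+$. The series $f+\sum_{j\ge0}\mu^{-j-1}W^jg$ converges to an eigenvector of $W$. Since $Z(W)$ is compact, $\bar\mu$ is an eigenvalue of $Z(W)^*$, and the same argument applies to $W^*$ and $D_-$.

$(ii)$ The singular values of $Z(W)$ are at most $C_N\|W\|j^{-N}$. Order the eigenvalues by decreasing modulus. Weyl's product inequality gives $|\lambda_j|^j\le(C_N\|W\|)^j(j!)^{-N}$, so
\[
|\lambda_j|\le\min\big(1,C_N'\|W\|j^{-N}\big).
\]
Sum over $j$, noting that $\|W\|\ge1$, and apply Lidskii's theorem \cite{S}.
\end{proof}

\subsection{Small deformations and the return kernel}
For small $0\le h\in C_c^\infty((0,1)\times\partial\Ob)$, let $B(h)$ be the loop with boundary $\{x+h(t,x)\nu(x):x\in\partial\Ob\}$, $0\le t\le1$. If $h$ is small in $C^2$, its bodies are strictly convex and its speed is small. The range of $B(h)-U(1)$ is supported in $|x|\le R-2$. We need Hadamard's variation formula to all orders.

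\begin{proposition}\label{prop_bump}
There is an absolute constant $d\ge3$ with the following property. Let $k\ge1$ and $\|h\|_{C^a}\le C_ak^a$ for all $a$. Let $\varphi$ be a finite energy solution for $\Ob$ at rest which is smooth in $0\le t\le1$, $|x|<R$. Then there are $\delta_l(h,\varphi)\in H$, supported in $|x|\le R-2$, such that for $N\ge1$, $s\ge0$ and $sk^d$ small,
\[
\Big\|(B(sh)-U(1))\varphi(0)-\sum_{l=1}^{N-1}s^l\delta_l(h,\varphi)\Big\|\le C_Nk^2(sk^d)^N .
\]
The constant is controlled by finitely many $C_a$ and finitely many derivatives of $\varphi$ near $\partial\Ob$. The term $\delta_1(h,\varphi)$ is the value at $t=1$ of the solution outside $\Ob$ with zero initial data and boundary values $-h\,\partial_\nu\varphi$.
\end{proposition}
\begin{proof}
Put $u_0=\varphi$. For $l\ge1$ let $u_l$ solve the wave equation outside $\Ob$ with zero initial data and boundary values
\[
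-\sum_{j=1}^l\frac{h^j}{j!}\,\partial_\nu^ju_{l-j}.
\]
By the higher energy estimates and Sobolev embedding, the $C^a$-norm of such a solution is bounded by the $C^{a+d-1}$-norm of its boundary values, with $d$ independent of $a$. Induction gives $\|u_l\|_{C^a}\le Ck^{a+dl}$.

Since $sh\ge0$, the sum $\sum_{l<N}s^lu_l$ is defined and solves the wave equation outside the deformed body. By Taylor's formula its values on the deformed boundary are $O(k^2(sk^d)^N)$ in $C^2$, and they vanish off the support of $h$. Subtract an extension of these values and apply \eqref{energy}. This proves the claim with $\delta_l=u_l(1)$.
\end{proof}

Consider next a loop $W_0=U(t_1)W'U(t_1)$ with $t_1\ge2t_0$. Then $Z(W_0)=Z(t_0)AZ(t_0)$, where $A$ is of trace class. The singular value decomposition of $A$ yields
\begin{equation}\label{svd}
Z(W_0)=\sum_i\alpha_i\lara{\cdot,\psi_i}\varphi_i,\qquad\sum_i|\alpha_i|<\infty,
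\end{equation}
where $\varphi_i$ and $\Rev\psi_i$ are images of unit vectors under $Z(t_0)$. Extend $\varphi_i,\psi_i$ to solutions for $\Ob$ at rest, and set $\wt\psi_i(t,x)=\overline{(\partial_t\psi_i)(-t,x)}$. The solutions $\varphi_i$ and $\wt\psi_i$ form bounded families of smooth functions in $0\le t\le1$, $|x|<R$. We define the \emph{return kernel} by
\begin{equation}\label{G}
G(X,X')=\sum_i\alpha_i\,\partial_\nu\varphi_i(X)\,\partial_\nu\wt\psi_i(X'),\qquad X,X'\in(0,1)\times\partial\Ob .
\end{equation}
It is smooth and has the following meaning. Let $u$ vanish for $t\le-1$ and have boundary values $f\in C_c^\infty((-1,0)\times\partial\Ob)$. Green's formula gives $u(0)\perp D_-$ and
\[
\lara{u(0),\psi_i}=\iint f(-t',x')\,\partial_\nu\wt\psi_i(t',x')\,dt'dx'.
\]
Hence $\iint G((t,x),(t',x'))f(-t',x')\,dt'dx'$ is the normal derivative of the solution at the point $x$, a time $t$ after the loop $W_0$ has been carried out.

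\begin{proposition}\label{prop_return}
Let $\U\subset\partial\Ob$ be open and non-empty. There are $p\in\U$, $t_1\ge2t_0$ and $h\ge0$, arbitrarily small in $C^2$, such that the return kernel of $W_0=U(t_1)B(h)U(t_1)$ satisfies $G(X_0,X_0)\ne0$ at $X_0=(\frac12,p)$.
\end{proposition}
\begin{proof}
We claim that $\Lambda(t_1+1,p,q)\neq0$ for some $t_1\ge2t_0$ and $p,q\in\U$. Suppose not, and take disjoint non-empty open sets $\U_1,\U_2\subset\U$. The Fourier--Laplace transform of $\Lambda$ on $\U_1\times\U_2$ is then entire. Up to sign, this transform is obtained by applying $\partial_{\nu_x}\partial_{\nu_y}$ to the resolvent kernel.

At the pole given by (F2), the leading Laurent coefficient of the resolvent kernel is a non-empty finite sum $\sum a_i(x)b_i(y)$. Each of the families $(a_i)$, $(b_i)$ consists of linearly independent solutions of the Helmholtz equation which vanish on $\partial\Ob$. By uniqueness in the Cauchy problem, their normal derivatives are linearly independent on $\U_1$ and $\U_2$, respectively. The pole therefore survives, a contradiction which proves the claim.

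Let $G_s$ be the return kernel of $U(t_1)B(sh)U(t_1)$. Apply Proposition \ref{prop_bump} to the solution with boundary values $f$ considered above. By (F1), its derivatives near $\partial\Ob$ at the time of the deformation are bounded in terms of $\|f\|_{L^1}$, and the second factor $U(t_1)$ smooths the remainder. We obtain
\[
G_s(X_0,X_0)=G_0(X_0,X_0)-s\iint\Lambda(t_1+\tfrac32-t,p,y)\,h(t,y)\,\Lambda(t_1+\tfrac12+t,y,p)\,dt\,dy+O(s^2).
\]
At $(t,y)=(\frac12,q)$ the product of the two kernels is $\Lambda(t_1+1,p,q)^2>0$. Choose $h\not\equiv0$ supported near this point. Then $G_s(X_0,X_0)\ne0$ for all small $s>0$.
\end{proof}

\section{Reflection at a vibrating wall}\label{sec_wall}
In this section $0<v<1$ is fixed, $c=\sqrt{1-v^2}$, and $j$ runs over the odd integers.

\subsection{The reflection matrix}
For $(\lambda,\xi)$ in a small neighbourhood of $(0,c)$ put
\[
p_j=p_j(\lambda,\xi)=\operatorname{sgn}(j)\sqrt{(j+\lambda)^2-\xi^2},\qquad p_j^0=p_j(0,c).
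\]
Thus $p^0_{\pm1}=\pm v$. The functions $\esp^{-i(j+\lambda)s+ip_jr}$ solve $u_{ss}-u_{rr}+\xi^2u=0$ and travel towards increasing $r$.

\begin{proposition}\label{prop_wall}
For small $w>0$ there are smooth functions $S_{j,\pm}(\lambda,\xi)$, which are $O(|j|^{-\infty})$ together with all their derivatives, such that
\begin{equation}\label{cell}
\esp^{-i(\pm1+\lambda)s-ip_{\pm1}r}+\sum_jS_{j,\pm}\,\esp^{-i(j+\lambda)s+ip_jr}=0\qquad\text{on }r=w\cos2s.
\end{equation}
The entries with $j=\pm1$, evaluated at $(0,c)$, form a matrix
\begin{equation}\label{S}
S=\begin{pmatrix}S_{++}&S_{+-}\\S_{-+}&S_{--}\end{pmatrix}=\begin{pmatrix}-1&-iwv\\iwv&-1\end{pmatrix}+O(w^2).
\end{equation}
\end{proposition}
\begin{proof}
Write $h(s)=w\cos2s$ and $p_j=j+\lambda+\beta_j$. Then $|\beta_j|\le1$, and $\beta_j$ and its derivatives are $O(1/|j|)$. Let $\beta$ act on $b(s)=\sum b_j\esp^{-ijs}$ as the Fourier multiplier $(\beta_j)$. We have
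\[
\sum_jb_j\esp^{-i(j+\lambda)s+ip_jh}=\esp^{-i\lambda(s-h)}Lb(s),\qquad Lb(s)=\sum_{l\ge0}\frac{(ih(s))^l}{l!}(\beta^lb)(s-h(s)).
\]
The operator $L$ acts on functions with $b(s+\pi)=-b(s)$. Its term $l=0$ is composition with a diffeomorphism, whose inverse is bounded on $L^2$ uniformly for small $w$. The remaining terms have total $L^2$-norm $O(w)$ and map $H^N$ into $H^{N+1}$. Hence $L$ is invertible on $L^2$, and then on every $H^N$. It depends smoothly on $(\lambda,\xi)$. This proves the first assertion.

Now take $(\lambda,\xi)=(0,c)$ and incident amplitudes $a_{\pm1}$, with $a_j=0$ otherwise. The equation to be solved is $\sum_j(a_j\esp^{-ip_jh}+b_j\esp^{ip_jh})\esp^{-ijs}=0$. It holds up to $O(w^2)$ in $L^2$ for
\[
b_j=-a_j+iw(p_{j-2}a_{j-2}+p_{j+2}a_{j+2}).
\]
The uniform bound for $L^{-1}$ gives \eqref{S}.
\end{proof}

\subsection{A chain of reflections}
Consider $J$ sites, each carrying a vector $a_l=(a_l^+,a_l^-)\in\C^2$. The \emph{transfer matrix} $\T$ on $\C^{2J}$ applies $S$ at each site, then moves the $+$ components one site to the right and the $-$ components one site to the left:
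\[
(\T a)_l^+=(Sa_{l-1})^+,\qquad(\T a)_l^-=(Sa_{l+1})^-,\qquad1\le l\le J,\qquad a_0=a_{J+1}=0 .
\]
Let $e$ be the vector whose only non-zero component is $e_1^+=1$. The amplitude leaving the chain on the left after $n$ steps is
\[
g_n=\big(S(\T^ne)_1\big)^- .
\]
By parity, $g_n=0$ for odd $n$.

\begin{proposition}\label{prop_chain}
For every sufficiently small $w>0$ there is a $J$ such that
\begin{itemize}
\item[(i)] the spectral radius $\rho$ of $\T$ is greater than $1$;
\item[(ii)] $\limsup_{n\to\infty}|g_n|^{1/n}=\rho$.
\end{itemize}
\end{proposition}
\begin{proof}
$(i)$ Put $D_\theta=\operatorname{diag}(\esp^{i\theta},\esp^{-i\theta})$. Sites at distance more than $n$ from both ends contribute to $\tr\T^n$ as in the infinite chain. Therefore
\[
m_n:=\lim_{J\to\infty}\frac{\tr\T^n}{J}=\frac1{2\pi}\int_0^{2\pi}\tr(D_\theta S)^n\,d\theta .
\]
If $\rho\le1$ for all $J$, then $|m_n|\le2$, and $\Phi(z)=\exp(-\sum_{n\ge1}m_nz^n/n)$ is holomorphic in the unit disc.

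By \eqref{S} we can write $S_{++}S_{--}=\alpha^2$ and $S_{+-}S_{-+}=\gamma^2$, with $\alpha=1+O(w^2)$ and $\gamma=wv+O(w^2)$. Put $E(z)=1+(\alpha^2-\gamma^2)z^2$. For small $z$,
\[
\Phi(z)=\exp\frac1{2\pi}\int_0^{2\pi}\log\big(E(z)-zS_{++}\esp^{i\theta}-zS_{--}\esp^{-i\theta}\big)\,d\theta=\frac{E+\sqrt{E^2-4\alpha^2z^2}}2 .
\]
Consequently, throughout the disc,
\[
(2\Phi-E)^2=\big(1-(\alpha+\gamma)^2z^2\big)\big(1-(\alpha-\gamma)^2z^2\big).
\]
For small $w$ we have $|\alpha+\gamma|>1>|\alpha-\gamma|$. The right-hand side then has a simple zero in the disc, which is impossible for a square.

$(ii)$ Let $\lambda\ne0$ be an eigenvalue of $\T$. Suppose $\T a=\lambda a$ and $(Sa_1)^-=0$. Then $a_1^+=0$, and $S_{--}\ne0$ gives $a_1=0$. It follows that $a_2^+=0$ and $(Sa_2)^-=0$, and by induction $a=0$.

A left eigenvector $y$ satisfies $\lambda(y_l^+,y_l^-)=(y_{l+1}^+,y_{l-1}^-)S$, with $y_0=y_{J+1}=0$. If $y_1^+=0$, then $S_{++}\ne0$ gives $y_2^+=0$ and $y_1=0$, and by induction $y=0$.

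Let $P_\lambda$ be the Riesz projection. Since no left eigenvector annihilates $e$, the vectors $\T^nP_\lambda e$ span the range of $P_\lambda$. The functional $a\mapsto(Sa_1)^-$ does not vanish on that range. Hence the rational function $\sum g_nz^n$ has a pole at $1/\lambda$, and $(ii)$ follows.
\end{proof}

\section{A convex amplifier}\label{sec_amp}
Fix $0<V\le1/4$ and set
\[
v=V/1000,\qquad\tau=1/v,\qquad\ell=c\tau,\qquad\omega=(v,0,c),\qquad\Psi(t,x)=\omega\cdot x-t.
\]
Choose $w\le V/10$ and $J$ as in Proposition \ref{prop_chain}. Let $n\to\infty$ through a sequence of even integers along which $|g_n|^{1/n}\to\rho$. Given $M\ge1$, let $k$ be the least element of $2\pi\tau\Z$ with $k\ge\esp^{n/M}$. Then
\begin{equation}\label{scales}
\esp^{ikv}=1,\qquad n\le M\log k,\qquad|g_n|=\rho^nk^{o(1)}=k^{M\log\rho+o(1)}.
\end{equation}
All asymptotic statements refer to this sequence, with $M$ fixed.

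\subsection{The body and its motion}
{\bf The body.}
Choose smooth convex functions $f_2,f_3\ge0$ on $\R$ such that $f_2=0$ on $[-1,1]$, $f_2(\pm2)\ge1$, $f_3=0$ on $[0.7\ell,(J+0.3)\ell]$, and $f_3\ge1$ at $0.5\ell$ and $(J+0.5)\ell$. For $\eps\ge0$ let
\[
K_\eps=\{x:\ x_1^2+f_2(x_2)+f_3(x_3)+\eps|x-(0,0,\ell)|^2\le1\}.
\]
These bodies are smooth and convex, and strictly convex for $\eps>0$. They lie in the box
\[
[-1,1]\times[-2,2]\times[0.5\ell,(J+0.5)\ell].
\]
The body $K_0$ contains $[-1,1]^2\times[0.7\ell,(J+0.3)\ell]$, so it has flat faces in the planes $x_1=\pm1$.

Fix a small $\eps_0>0$. The open set
\[
\U=\{p\in\partial K_{\eps_0}:\ \nu\cdot\omega>0,\ \nu_1>0,\ 0.7\ell<p_3<0.8\ell\}
\]
is non-empty, since the normal near $(1,0,0.75\ell)$ tends to $(1,0,0)$ as $\eps_0\to0$. Apply Proposition \ref{prop_return} to $K_{\eps_0}$, with $R=(J+1)\ell+100$. This fixes $p\in\U$ and a loop $W_0$ of strictly convex bodies with speed less than $V$. Both are independent of $M$ and $k$.

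The ray $x(t)=(1,0,\ell)+t\omega$ has third coordinate $p_3$ at a time $t_p\in(-0.3\tau,-0.2\tau)$. We take
\[
\Ob=K_{\eps_0}+x(t_p)-p
\]
as the body at rest, and translate $p$, $\U$, $W_0$ and the ball of Section \ref{sec_basic} with it. We identify $I=[t_p-\frac12,t_p+\frac12]$ with $[0,1]$. The ray thus leaves the boundary at $X_0$.

{\bf The slow motion.}
Let $\Pi=(0,1)\times(-1,1)\times\R$. For $0\le m\le n$ put $r_m=1-x_1$ if $m$ is even and $r_m=x_1$ if $m$ is odd. We choose a smooth motion $K_{\eps(t)}+\Gamma(t)$, with $\Gamma_3=0$, as follows.
\begin{itemize}
\item[(m1)] For $t\le t_p+1$ the body is $\Ob$.
\item[(m2)] Between $t_p+1$ and $-\tau/10$ it is first translated by $(-4,0,0)$ along a straight line. Then $\eps$ is lowered to $0$, and the body is carried to $\Gamma=(2,0,0)$ without meeting $\Pi$.
\item[(m3)] For $|t-m\tau|\le\tau/10$ we have $\eps=0$, and $\Gamma=(2,0,0)$ for even $m$, $\Gamma=(-1,0,0)$ for odd $m$. The body then lies in $r_m\le0$ and has a flat face in $r_m=0$. Between these intervals $K_0$ is carried round $\Pi$ without meeting it.
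\item[(m4)] The body at time $t\ge n\tau$ is the body at time $n\tau-t$.
\end{itemize}
To go round $\Pi$ it suffices to pass along $\Gamma_2=3$. Each transfer has length at most $20$ and lasts at least $\tau/11$. For small $\eps_0$ we can therefore keep $|\Gamma'|$ and the normal speed below $V/2$.

{\bf The vibration.}
Take $\chi_0\in C_c^\infty((-3,3);[0,1])$ equal to $1$ on $[-2,2]$. For $|t-m\tau|\le3$ we add a translation in the $x_1$-direction which places the flat face at
\[
r_m=\frac wk\,\chi_0(t-m\tau)\cos2kt .
\]
Call the resulting motion $\Ob_k(t)$. Its speed is less than $V$ for large $k$. Let $W_k$ be the loop given by $\Ob_k(t)$ between the intervals $I$ and $n\tau-I$.

Choose a smooth compactly supported field $\zeta_0$ with $|\zeta_0|\le1/2$ and $\zeta_0=\nu/2$ on $\partial K_0$. For small $\eps_0$, the field obtained by translating $\zeta_0$ with the body is admissible in \eqref{energy}. Its Lipschitz constant does not depend on $k$ or $M$. Hence all forward propagators between times in this loop have norm $O(k^{C_1M})$, with $C_1$ fixed. In particular,
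\begin{equation}\label{moderate}
\|W_k\|\le Ck^{C_1M}.
\end{equation}

\subsection{Construction of the parametrix}
We call a function \emph{negligible} if all its derivatives are $O(k^{-\infty})$. Write $Y=(t,x_2,x_3)$ and $Y_{m,l}=(m\tau,0,l\ell)$. The point of the plane $r_m=0$ with coordinates $Y_{m,l}$, where $0\le m\le n$ and $1\le l\le J$, is called the \emph{event} $(m,l)$.

Since $\nu\cdot\omega>0$ at $p$, the rays of velocity $\omega$ define a local diffeomorphism $Y\mapsto X(Y)\in I\times\partial\Ob$ with $X(0)=X_0$. Here $X(Y)$ is the starting point of the ray which reaches $r_0=0$ at $Y_{0,1}+Y$. Fix a small compact neighbourhood $\mathcal N$ of $X_0$ in the interior of $I\times\U$, corresponding to a subset of $|Y|\le1/4$.

Let $f$ be smooth and supported in $\mathcal N$. Let $u$ be the solution outside $\Ob_k(t)$ which vanishes before $I$ and has boundary values $f\esp^{ik\Psi}$. We approximate $u$ up to the time $t_*=n\tau+\tau/20$. All estimates will be uniform for $f$ in bounded subsets of $C^\infty$.

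{\bf The incident beam.}
The phase $\Psi$ solves the eikonal equation. Solve the transport equations along the forward rays from $\mathcal N$, with boundary values $f$, and sum the resulting series asymptotically. This gives an amplitude $A\sim\sum_{l\ge0}k^{-l}A_l$, supported on these rays, such that $\Box(\esp^{ik\Psi}A)$ is negligible. The leading term is constant along the rays. The trace $a(Y)$ of $A$ on $r_0=0$, centred at $Y_{0,1}$, is supported in $|Y|\le1/4$, and
\begin{equation}\label{profile}
a(Y)=f(X(Y))+O(k^{-1})\qquad\text{in }C^\infty .
\end{equation}
Each ray stays beyond the tangent plane at its starting point. Since $\nu_1>0$ on $\U$, the first translation in (m2) moves the body away from this plane. Afterwards the ray is in $\Pi$ until it reaches $r_0=0$. So the beam next meets the body at the event $(0,1)$.

{\bf Waves attached to an event.}
Put $\eta\cdot Y=-\eta_0t+\eta_2x_2+\eta_3x_3$, and define Fourier multipliers by $\mathsf a(D)\esp^{i\eta\cdot Y}=\mathsf a(\eta)\esp^{i\eta\cdot Y}$. For $|\eta|\le k^{1/4}$ evaluate $p_j$ and $S_{j,\pm}$ at
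\[
\lambda=\eta_0/k,\qquad\xi=\big((\eta_2/k)^2+(c+\eta_3/k)^2\big)^{1/2}.
\]
Taylor's formula gives, uniformly in $j$,
\[
kp_j=kp_j^0-\eta\cdot\sigma_j+q_j(\eta),\qquad\sigma_j=\frac{(j,0,c)}{p_j^0},\qquad\partial^\alpha q_j=O(k^{-1/2-|\alpha|/4}).
\]
Note that $\sigma_{\pm1}=(\tau,0,\pm\ell)$, while the first component of $\sigma_j$ lies in $(1,2)$ for $|j|\ge3$.

If $b$ has spectrum in $|\eta|\le k^{1/4}$, then
\begin{equation}\label{wave}
\esp^{ik(-jt+cx_3+p_j^0r)}\,\big(\esp^{irq_j(D)}b\big)(Y-Y_{m,l}-r\sigma_j)
\end{equation}
is an exact solution of the free wave equation, both for $r=r_m$ and for $r=-r_m$. We call these the \emph{outgoing} and the \emph{incoming} wave at $(m,l)$, with index $j$ and profile $b$. They have two properties.
\begin{itemize}
\item[-] Take incoming waves with indices $\pm1$ and profiles $a^\pm$, and outgoing waves of all indices with profiles $S_{j,+}(D)a^++S_{j,-}(D)a^-$. By \eqref{cell}, their sum vanishes on $r_m=(w/k)\cos2kt$.
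\item[-] We have $r_{m+1}=1-r_m$ and $\esp^{ikv}=1$. Hence the outgoing wave at $(m,l)$ with index $\pm1$ and profile $b$ equals the incoming wave at $(m+1,l\pm1)$ with the same index and profile $\esp^{iq_{\pm1}(D)}b$.
\end{itemize}

Let $\kappa\in C_c^\infty(\R^3)$ be $1$ on the ball of radius $1/2$ and supported in the ball of radius $3/4$. We start at $(0,1)$ with the incoming wave of index $1$ and profile $\kappa(k^{-1/4}D)a$. Near the wall it differs negligibly from $\esp^{ik\Psi}A$, because the two amplitudes have expansions which solve the same transport equations with the same data on $r_0=0$. The two rules above then determine waves at all the events. The incoming profiles at time $m\tau$ are the components of
\[
\big(\T(D)^me\big)\,\kappa(k^{-1/4}D)a,\qquad\text{where}\quad\partial^\alpha(\T(\eta)-\T)=O(k^{-1/2-|\alpha|/4}).
\]

Since $m\le M\log k$, for $|r|\le C\log k$ every amplitude $\esp^{irq_j(D)}b$ has the form $\mathsf a(D)a$. Here $\mathsf a$ is supported in $|\eta|\le k^{1/4}$ and
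\[
|\partial^\alpha\mathsf a(\eta)|\le C_{\alpha,N}|j|^{-N}k^{C'M-|\alpha|/5},
\]
with $C'$ independent of $\alpha$ and $N$. Integrate by parts in the kernel of $\mathsf a(D)$ and recall the support of $a$. It follows that these amplitudes are negligible outside the ball of radius $1/2$, with rapid decay in $j$.

{\bf Localisation.}
We may therefore multiply each outgoing wave by $\kappa(Y-Y_{m,l}-r_m\sigma_j)$, with a negligible error. It is then supported in a tube. We retain the part $r_m\ge-v$ of the tube. If the wave is incoming at another event, we also require $r_{m+1}\ge-v$. The incident beam is stopped at $r_0=-v$. All these end sections lie in the interior of the body, behind its flat face, so the truncated waves are smooth outside the body.

The tubes meet the boundary only near the events at their ends, for the following reasons.
\begin{itemize}
\item[-] For $j=\pm1$, the part $0<r_m<1$ of the tube lies in $\Pi$. The body enters $\Pi$ only by $O(1/k)$, during the vibrations. If $l\pm1\notin\{1,\dots,J\}$, the part $r_m\ge0.6$ lies beyond the range of $x_3$ on the body.
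\item[-] For $|j|\ge3$ and $t\ge m\tau+1$, the tube lies in $r_m\ge(t-m\tau-1)/2$. The body lies in $r_m\le V(t-m\tau-\tau/10)_++O(1/k)$.
\end{itemize}

Let $u_{\rm app}$ be the sum of the incident beam and all the truncated outgoing waves. For $t\le t_*$ it is supported in a set of diameter $O(\log k)$, and $\Box u_{\rm app}$ is negligible. Near each event the boundary is the surface $r_m=(w/k)\cos2kt$, so the boundary values of $u_{\rm app}$ are negligible there. Elsewhere they agree with those of $u$. Subtract a negligible extension of the boundary error and apply \eqref{energy}, which loses only the factor $k^{C_1M}$. We conclude that
\begin{equation}\label{approx}
\|u(t)-u_{\rm app}(t)\|=O(k^{-\infty}),\qquad t\le t_* .
\end{equation}

\subsection{The returning wave}
Let $\wt f$ also be smooth and supported in $\mathcal N$. Let $\wt u$ be the solution which vanishes before $I$ and has boundary values $\wt f\esp^{-ik\Psi}$, and put $z(t,x)=\wt u(n\tau-t,x)$. By (m4), both $u$ and $z$ solve \eqref{mixed} for $t_*\le t\le n\tau-t_p-\frac12$. Thus $[u,z]$ is constant on this interval. For $Y=(t,x_2,x_3)$ write $Y^*=(-t,x_2,x_3)$.

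\begin{proposition}\label{prop_amp}
Uniformly for $f,\wt f$ in bounded subsets of $C^\infty$,
\[
[u,z]=2ikv\,\esp^{ikn\tau}g_n\Big(\int f(X(Y))\,\wt f(X(Y^*))\,dY+o(1)\Big).
\]
\end{proposition}
\begin{proof}
We compute at $t=t_*$. Put $Y'=Y-Y_{n,1}-r_n\sigma_{-1}$. At time $-\tau/20$ the solution $\wt u$ is still an incident beam. Hence, up to $O(k^{-\infty})$ in energy,
\[
z=\esp^{ikn\tau}\esp^{-ik(t+\omega\cdot x)}\big(\wt f(X(Y'^*))+O(k^{-1})\big),
\]
with an amplitude supported in $|Y'|\le1/4$. On this support $0<x_1<1$ and $|x_3-0.95\ell|\le2$.

The waves with $|j|\ge3$ have left the slab $0<x_1<1$ by time $t_*$. Comparing the values of $x_3$ shows that, among the remaining terms of $u_{\rm app}$, only the outgoing wave of index $-1$ at $(n,1)$ meets the support. There it equals
\[
\esp^{ik(t+\omega\cdot x)}\big(\esp^{ir_nq_{-1}(D)}g_n(D)\kappa(k^{-1/4}D)a\big)(Y'),\qquad g_n(\eta)=\big(S(\eta)(\T(\eta)^ne)_1\big)^- .
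\]

For $m\le n$ we have $\|\T^m\|\le L\rho^m$ with $L=C(1+n)^{2J}$. Expanding the product gives
\[
\|\T(\eta)^n-\T^n\|\le L\rho^n\big((1+CLk^{-1/2})^n-1\big)=O(k^{-1/3}\rho^n).
\]
By \eqref{scales}, $g_n(\eta)=g_n(1+o(1))$ uniformly in $|\eta|\le k^{1/4}$. The Fourier transform of $a$ is bounded in the Schwartz space. By \eqref{profile}, the amplitude of the wave is therefore $g_n(f(X(Y'))+o(1))$ uniformly, and its time derivative is $O(|g_n|)$.

In $\int(u_tz-uz_t)\,dx$ the phases cancel, and their derivatives give the factor $2ik$. Finally, $dx=v\,dY'$ at fixed $t$. The errors in \eqref{approx} contribute $O(k^{-\infty})$.
\end{proof}

\section{Exponentially growing solutions}\label{sec_main}

\subsection{The main theorem}
A motion is \emph{non-trapping} if for every ball there is a time within which all generalised rays starting in that ball, at any moment, leave it for good.

\begin{theorem}\label{theo_main}
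For every $V>0$ there are $T>0$ and a smooth $T$-periodic family of compact bodies $\Ob(t)\subset\R^3$ with the following properties.
\begin{itemize}
\item[(i)] Every $\Ob(t)$ is strictly convex, the normal speed is less than $V$, and the motion is non-trapping.
\item[(ii)] Problem \eqref{mixed} has a non-zero finite energy solution with $u(t+T,x)=\mu u(t,x)$, where $|\mu|>1$.
\item[(iii)] For all initial data outside a closed hyperplane of the energy space, the solution satisfies $\|u(t)\|\ge c_u|\mu|^{t/T}$ for $t\ge0$, with $c_u>0$.
\end{itemize}
\end{theorem}
\begin{proof}
We may assume $V\le1/4$, and we use the objects of Section \ref{sec_amp}. Since $G(X_0,X_0)\ne0$, we can fix a smooth $\chi\ge0$, with $\chi(X_0)>0$ and sufficiently small support in $\mathcal N$, such that
\[
\gamma_0:=\frac14\int\chi(X(Y))\,\chi(X(Y^*))\,G(X(Y),X(Y^*))\,dY\neq0 .
\]
Next fix $M\ge1$ with
\begin{equation}\label{M}
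M\log\rho>2d+2,
\end{equation}
where $d$ is the constant of Proposition \ref{prop_bump}.

Put $h_\theta=\chi\,(1+\cos(k\Psi+\theta))$ on $I\times\partial\Ob$. Let $\check B(h)=\Rev B(h)^{-1}\Rev$ be the loop $B(h)$ run backwards, placed on the interval $n\tau-I$. Consider the loops
\begin{equation}\label{family}
W=W_0W_1,\qquad W_1=\check B(s'h_{\theta'})\,W_k\,B(sh_\theta),\qquad0\le s,s'\le k^{-d-1},\quad\theta,\theta'\in\R .
\end{equation}
For large $k$ they consist of convex bodies and have speed less than $V$. We claim that for some of them $Z(W)$ has an eigenvalue of modulus greater than $1$.

Suppose not, and put $F(s,s')=\tr Z(W)$. By \eqref{moderate} and Proposition \ref{prop_LP}$(ii)$ with $N\ge C_1M$,
\begin{equation}\label{upper}
|F(s,s')|\le Ck,
\end{equation}
uniformly in the four parameters. On the other hand, \eqref{svd} gives
\[
F(s,s')=\sum_i\alpha_i\lara{W_1\varphi_i,\psi_i}.
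\]

We first rewrite the dependence on $s'$. For $y\in H$ supported in $|x|\le R-2$, integration by parts gives $\lara{y,\psi_i}=[y,\Rev\wt\psi_i(0)]$. Here we may cut off the data of $\wt\psi_i$ in $R-1<|x|<R$. They then belong to $H$, and the solution is unchanged near $\partial\Ob$ for $0\le t\le1$. Conservation of the bilinear form now gives, for all $y\in H$,
\[
\lara{(\check B(h)-U(1))y,\psi_i}=[y,\Rev(B(h)-U(1))\wt\psi_i(0)].
\]
Consequently
\begin{multline*}
F(s,s')-F(s,0)-F(0,s')+F(0,0)\\
=\sum_i\alpha_i\big[W_k(B(sh_\theta)-U(1))\varphi_i(0),\ \Rev(B(s'h_{\theta'})-U(1))\wt\psi_i(0)\big].
\end{multline*}
By Proposition \ref{prop_bump} and \eqref{moderate}, the right-hand side is a polynomial of degree less than $N$ in each of $s,s'$, up to an error $O(k^{C_1M+4-N})$. Fix $N>C_1M+4$. By \eqref{upper} the polynomial is $O(k)$ on $[0,k^{-d-1}]^2$. Rescale to the unit square and use the equivalence of norms on polynomials of bounded degree. For the coefficient of $ss'$ we obtain
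\begin{equation}\label{coefficient}
\sum_i\alpha_i\big[W_k\delta_1(h_\theta,\varphi_i),\Rev\delta_1(h_{\theta'},\wt\psi_i)\big]=O(k^{2d+3}),
\end{equation}
uniformly in $\theta,\theta'$. The exponent here does not depend on $M$.

Take the Fourier coefficient of $\esp^{i(\theta-\theta')}$ in \eqref{coefficient}. By the description of $\delta_1$, the $i$-th bracket becomes the quantity $[u,z]$ of Proposition \ref{prop_amp}, with
\[
f=-\tfrac12\chi\,\partial_\nu\varphi_i,\qquad\wt f=-\tfrac12\chi\,\partial_\nu\wt\psi_i .
\]
These functions are bounded in $C^\infty$, and $\sum|\alpha_i|<\infty$. Summing over $i$ and using \eqref{G}, we find
\[
2ikv\,\esp^{ikn\tau}g_n(\gamma_0+o(1))=O(k^{2d+3}).
\]
This contradicts \eqref{scales} and \eqref{M}, and the claim is proved.

Fix a loop \eqref{family} as in the claim. Its bodies are strictly convex except when $\eps(t)=0$. Replace $\eps(t)$ by $\eps(t)+\delta\chi_1(t)$, where $\chi_1\ge0$ is smooth, supported inside the time interval of $W_k$, and positive wherever $\eps(t)=0$. As $\delta\to0$ the new motions converge in $C^\infty$ to the old one. After a change of variables to a common domain, the energy estimate shows that their propagators $W_1^\delta$ converge strongly to $W_1$.

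Since $Z(W_0)$ is compact, $Z(W_1^\delta)Z(W_0)$ converges in norm. This operator has the same non-zero eigenvalues as $Z(W_0W_1^\delta)$. For small $\delta>0$ the latter therefore has an eigenvalue $\mu$ with $|\mu|>1$. All the bodies are now strictly convex, and the speed is still less than $V$.

Let $\Ob(t)$ be the periodic continuation of the loop $W=W_0W_1^\delta$. Proposition \ref{prop_LP}$(i)$ gives $(ii)$. It also gives $g\ne0$ with $W^*g=\bar\mu g$, so that $\lara{W^jy,g}=\mu^j\lara{y,g}$. The propagators over times at most $T$ have uniformly bounded inverses, and $(iii)$ follows for $y\notin g^\perp$.

It remains to check that the motion is non-trapping. In each period the body is at rest for a time longer than $4R$. Outside a strictly convex body at rest, a generalised ray consists of at most two straight segments. So every ray in the ball $|x|<R$ leaves it during the next such interval at the latest. It then continues along a straight line and never returns.
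\end{proof}

\subsection{Remarks}
\begin{remark}
The solution in Theorem \ref{theo_main}$(ii)$ does not vanish identically in $|x|<R$, for otherwise its energy would be constant. Its local energy, integrated over a period, is thus multiplied by $|\mu|^2$ from one period to the next. The spectral hypothesis in the decay theorems of \cite{K,P06} therefore cannot be replaced by strict convexity together with any universal bound on the speed.
\end{remark}

\begin{remark}
The body depends on $V$ and becomes longer as $V\to0$. The theorem makes no assertion about slow motions of a body of prescribed shape, and it is consistent with the sufficient conditions for decay in \cite{C,CS76}. The construction needs two dimensions transverse to the rod, in which the body goes round the wave. It does not apply in the plane.
\end{remark}

\end{document}
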